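\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ox}{\otimes}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ct}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Tensor Decomposition in Quasi-Polynomial Time]{Flattenings and Worst-Case Tensor Decomposition in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a quasi-polynomial time algorithm that writes an arbitrary tensor of rank $k$, of any order, as a sum of quasi-polynomially many rank one tensors. It works over every field of characteristic zero without extending the field. The same is shown for sums of powers of linear forms.
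\end{abstract}

\maketitle

\section{Introduction}

Tensor decomposition is the problem of finding a short expression for a given tensor as a sum of rank one tensors. In complexity theory it is known as proper reconstruction of set-multilinear depth three circuits. Fast algorithms exist for generic inputs, but the known worst-case algorithms for tensors of arbitrary order take time at least exponential in the rank. We show that quasi-polynomial time suffices when the output may have quasi-polynomial length. Throughout, $\FF$ is a field of characteristic zero.

\begin{definition}
Let $V_1=\cdots=V_d=\FF^n$, and put $V_I=\bigotimes_{i\in I}V_i$ for $I\subset[d]$. A \emph{decomposition of length $r$} of $T\in V_{[d]}^*$ is an expression
\[
T=\sum_{j=1}^r\ell_{j1}\ox\cdots\ox\ell_{jd},\qquad \ell_{ji}\in V_i^*.
\]
The least length is the \emph{rank} of $T$. A \emph{black box} for $T$ returns $T(v_1\ox\cdots\ox v_d)$ on the query $(v_1,\ldots,v_d)$.
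\end{definition}

The algorithm needs less than a bound on the rank.

\begin{definition}
The \emph{flattenings} of $T$ are the induced maps $V_{[d]\smallsetminus I}\to V_I^*$. Let $\Fr(T)$ be the largest of their ranks, over all $I\subset[d]$.
\end{definition}

This number is at most the rank of $T$, and at most its border rank over $\overline{\FF}$. We write $Q(k)=2^{(\log_2 4k)^C}$, where $C$ is a sufficiently large absolute constant. Running time counts field operations and queries.

\begin{theorem}\label{main}
There is a randomized algorithm which, given $k$ and a black box for a tensor $T$ with $\Fr(T)\leq k$, runs in time $(nd)^{O(1)}Q(k)$ and with probability at least $2/3$ outputs a decomposition of $T$ over $\FF$ of length at most $d^2Q(k)$.
\end{theorem}

\begin{remark}
The previous worst-case algorithms are those of Bhargava, Saraf and Volkovich \cite{BSV}, Peleg, Shpilka and Volk \cite{PSV}, and Bhargava and Shringi \cite{BS}. For rank $k$ the fastest takes time
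\[
(nd)^{O(1)}2^{k^{O(1)}}.
\]
They find a shortest decomposition, which is an NP-hard task \cite{Has}. The polynomial time algorithms of \cite{BBBKV,KS} output a branching program, and expanding it can give $k^{d-1}$ terms.
\end{remark}

\begin{remark}
Our time and length are polynomial in $nd$ for $k$ up to $2^{(\log nd)^c}$, for some $c>0$, whereas the earlier algorithms are polynomial for $k$ up to $(\log nd)^c$. We do not obtain a shortest decomposition, or a bound polynomial in $k$. The constant $C$ has not been optimized.
\end{remark}

\begin{definition}
A \emph{Waring decomposition} of a form $f$ of degree $d$ on $\FF^n$ is an expression $f=\sum_jc_j\ell_j^d$ with $c_j\in\FF$ and $\ell_j$ linear. Let $\Fr(f)$ be the maximum over $j$ of the dimension of the space of $j$th order partial derivatives of $f$.
\end{definition}

\begin{theorem}\label{waring}
There is a randomized algorithm which, given $k$ and a black box for a form $f$ with $\Fr(f)\leq k$, runs in time $(nd)^{O(1)}Q(k)$ and with probability at least $2/3$ outputs a Waring decomposition of $f$ over $\FF$ of length at most $d^3Q(k)$.
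\end{theorem}

\begin{remark}
The hypothesis holds when $f$ has border Waring rank $k$. For such forms over $\mathbb{C}$, decompositions of length $4^kd$ \cite{DGIJL} and $d\,k^{10\sqrt k}$ \cite{Shp} were known to exist.
\end{remark}

If a polynomial has a read-once oblivious algebraic branching program (ROABP) of width $k$ in every variable order, then its coefficient tensor has $\Fr\leq k$ \cite{Nis}. Any one of these programs serves as a black box for that tensor. Hence:

\begin{corollary}
Suppose that a polynomial in $d$ variables, of degree less than $n$ in each, has an ROABP of width $k$ in every order. Given one of them, we can write the polynomial as a sum of at most $d^2Q(k)$ products of univariate polynomials in randomized time $(nd)^{O(1)}Q(k)$.
\end{corollary}

The relative power of these two models is asked about in \cite{GKS,RT,BT}, where the goal is a simulation of polynomial size. Faster decomposition algorithms are available under extra hypotheses, for example for generic tensors of order three through Koszul-Young flattenings \cite{KMW}, and for sums of high powers \cite{KST}.

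\section{Background}

Fix an integer $t=O(\log 2k)$ with $2^t>k$, larger than a suitable absolute constant. We write $z\ct T$ for the contraction of $T$ with $z$, and
\[
U_I=\{z\ct T: z\in V_{[d]\smallsetminus I}\}\subset V_I^*.
\]
Contractions, linear maps on the factors, grouping of factors and field extensions do not increase $\Fr$. In particular, if $\Fr(T)\leq k$, then $\dim U_I\leq k$ and every element of $U_I$ has $\Fr\leq k$.

The algorithms do linear algebra on black boxes by sampling. The span of $m$ tensors is mapped injectively by evaluation at $m$ random product vectors, and $U_I$ is spanned by the contractions of $T$ with $k$ random product vectors. Each random choice below only has to avoid the zeros of a nonzero polynomial whose degree is polynomially bounded in the running time. By the Schwartz-Zippel lemma, if coordinates are drawn from a polynomially long interval of integers, all choices succeed together with probability at least $2/3$. We assume that they do.

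Power series appear in the analysis, though not in the algorithms. For a field $K\supset\FF$ put
\[
\OO=\bigcup_{L\geq1}K[[\eps^{1/L}]],
\]
with valuation $\val$ normalized by $\val\eps=1$. We enlarge $K$ whenever needed. Finitely many elements always lie in a common discrete valuation ring $K[[\eps^{1/L}]]$. The valuation of a vector is the least valuation of its coordinates, and a vector is \emph{primitive} if its valuation is $0$. A derivation of $K$ extends to every larger field and acts on $\OO$ coefficientwise. No $\OO$-linear combination of such derivations decreases valuations.

We use the following consequence of resolution of singularities.

\begin{prop}[see \cite{Hir}]\label{res}
Let $X$ be a smooth variety over an algebraically closed field of characteristic zero, and let finitely many maps of vector bundles on $X$ be given. There is a projective birational map $\rho:X'\to X$, with $X'$ smooth, such that the pulled back maps have locally free images. Moreover $R\rho_*\OO_{X'}=\OO_X$.
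\end{prop}

\section{A Preliminary Result}

We first prove a Nullstellensatz for tensors with small flattenings. It says that the multilinear relations of such a tensor have approximate common zeros.

\begin{definition}
Let $\tau$ be a tensor over $\OO$ whose factors include a space $W$ and planes $E_a$, $a\in P$. A \emph{relation} is an element $j\in W\ox E_P\ox\OO$ with $j\ct\tau\equiv0\bmod\eps$. A \emph{point} on $P$ is a product $\xi=\bigotimes_{a\in P}\xi_a$ of primitive vectors $\xi_a\in E_a^*\ox\OO$, possibly over a larger field $K$. The \emph{fiber} $W(\xi)$ is the quotient of $W\ox\OO$ by the span of the values $\xi(j)$ of all relations.
\end{definition}

\begin{prop}\label{null}
Let $q\geq t^2$ be even. Let $\tau$ be a tensor over $\OO$ on spaces $W_1,\ldots,W_{q^2}$ and planes $E_1,\ldots,E_{q^5}$, with $\Fr(\tau)\leq k$ over the fraction field. Suppose that $y_r\in W_r\ox\OO$ satisfy
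\[
\val\big((y_1\ox\cdots\ox y_{q^2})\ct\tau\big)\leq\tfrac12.
\]
Then for more than half of the $q$-element sets $P\subset[q^5]$ there are an index $r$ and a point $\xi$ on $P$ such that $y_r\neq0$ in $W_r(\xi)$.
\end{prop}

Take $K$ algebraically closed, and choose $\pi=\eps^{1/L}$ so that the data are defined over $K[[\pi]]$. The relations are then generated by relations that are polynomial in $\pi$. Put $N=q+2$. Our first lemma is a division theorem of Brian\c{c}on-Skoda type. The cohomological method goes back to Lipman and Teissier \cite{LT} and, in the global setting, to Ein and Lazarsfeld \cite{EL}.

\begin{lemma}\label{division}
Let $|P|=q$, and suppose that $y_r=0$ in $W_r(\xi)$ for $r=1,\ldots,N$ and all points $\xi$ on $P$. Then for every $f\in\bigotimes_{a\in P}S^NE_a$, the element $y_1\ox\cdots\ox y_N\ox f$ lies in the module generated over $K[\pi]\ox\bigotimes_{a\in P}S^\bullet E_a$ by the relations of the $W_r$, each tensored with the other $N-1$ spaces.
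\end{lemma}

\begin{proof}
Let $X=\prod_{a\in P}\mathbb{P}E_a^*\times\mathbb{A}^1$, with coordinate $\pi$ on the last factor, and let $H=\OO_X(1,\ldots,1)$. Generators of the relations of $W_r$ give a complex
\[
\mathcal{C}_r=\big[(H^{-1})^{\oplus m_r}\to W_r\ox\OO_X\big]
\]
in degrees $-1$ and $0$. Choose $\rho:X'\to X$ by Proposition \ref{res}, and consider the local ring of a prime divisor of $X'$. If $\pi$ is a unit there, the differential of $\rho^*\mathcal{C}_r$ is onto, since every multiple of $\pi^L$ is a relation. Otherwise the completed local ring defines a point on $P$. In both cases $y_r$ lies in the image of the differential over that ring. The image is locally free and $X'$ is normal, so $y_r$ is a global section of it.

It follows that $y_r:\OO_{X'}\to\rho^*\mathcal{C}_r$ factors in the derived category through $\mathcal{K}_r[1]$, where the vector bundle $\mathcal{K}_r$ is the kernel of the differential. Put $\mathcal{C}=\bigotimes_r\mathcal{C}_r$. The class of $y_1\ox\cdots\ox y_N$ in $\mathbb{H}^0(X',\rho^*\mathcal{C})=\mathbb{H}^0(X,\mathcal{C})$ then comes from $H^N(X',\bigotimes_r\mathcal{K}_r)$, which is zero because $N>\dim X'$. So its product with $f$ is zero in $\mathbb{H}^0(X,\mathcal{C}\ox H^N)$. The terms of $\mathcal{C}\ox H^N$ are sums of nonnegative powers of $H$ and have no higher cohomology. This group is therefore the cokernel of the last differential on global sections.
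\end{proof}

The tensor $\tau$ only has degree one in each plane, so we need to compare degree $N$ with degree one. Call a multigraded module $M$ over $(K[\pi]/\pi^L)\ox\bigotimes_{a\leq q^5}S^\bullet E_a$ \emph{admissible} if it is finitely generated in degree zero, is defined by relations in squarefree degrees, and each squarefree piece $M_S$, $S\subset[q^5]$, has at most $k$ generators over $K[\pi]$. For $P\subset S$ let $h(S,P)=h_M(S,P)$ be the dimension over $K$ of the piece that has degree $N$ on $P$, degree $1$ on $S\smallsetminus P$ and degree $0$ elsewhere. Put $h(S)=h(S,\emptyset)$.

The next proof uses rank concentration after a generic shift, an idea from \cite{ASS,FSS}.

\begin{lemma}\label{monomials}
Let $M$ be admissible and $P\subset S$.
\begin{enumerate}
\item $h(S,P)\leq N^th(S)$, and the average of $h(S,P)$ over the $q$-element subsets $P$ of $S$ is at most $(1+Nq/|S|)^th(S)$.
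\item There are $\rho_a\in[0,1]$, $a\in S\smallsetminus P$, with $\sum\rho_a\leq t$ and $h(S\smallsetminus a,P)\geq(1-\rho_a)h(S,P)$.
\item $h(S,P\cup a)\geq Nh(S,P)-(N-1)h(S\smallsetminus a,P)$ for $a\in S\smallsetminus P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_a,v_a$ be a basis of $E_a$. Adjoin indeterminates $c_a$ to $K$ and put $g_a=u_a+c_av_a$. Each graded piece is spanned by monomials $\pi^le_iv^\alpha$, where the $e_i$ generate $M$ and we omit the powers of the $g_a$ that fill up the degree. Order these by decreasing $l$, then by $i$, then lexicographically by $\alpha$. A monomial is \emph{standard} if it is not in the span of earlier ones. The standard monomials form a basis.

In $M_S$, at most $k$ standard monomials have a given $l$. Differentiating a linear dependence with respect to $c_a$ shows that if $\pi^le_iv^A$ is not standard and $a\in S\smallsetminus A$, then $\pi^le_iv^{A\cup a}$ is not standard. Hence a standard monomial $\pi^le_iv^A$ has $2^{|A|}\leq k$, so $|A|<t$.

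A monomial multiple of a nonstandard monomial is nonstandard. Thus a standard monomial $\pi^le_iv^\alpha$ counted by $h(S,P)$ has a support $A$ for which $\pi^le_iv^A$ is standard in $M_S$. There are $N^{|A\cap P|}$ exponents with support $A$. For random $P$ the mean of this number is at most
\[
\sum_{J\subset A}N^{|J|}\Pr[J\subset P]\leq(1+Nq/|S|)^t.
\]
This proves (1).

For (2), let $\rho_a$ be the fraction of the standard monomials counted by $h(S,P)$ that involve $v_a$. The others are independent multiples of $g_a$.

For (3), fix the degrees outside $a$. We get a module over $S^\bullet E_a$ with $h_0=h(S\smallsetminus a,P)$ generators and $2h_0-h_1$ linear relations, where $h_1=h(S,P)$. In degree $N$ it has dimension at least $(N+1)h_0-N(2h_0-h_1)$.
\end{proof}

For the rest of the section, choose an integer $\sigma\in(q^5/2,q^5]$, a set $S$ of size $\sigma$ and a subset $P\subset S$ of size $q$, each uniformly at random.

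\begin{lemma}\label{raise}
If $M$ is admissible and $h(S)\geq L/2$ for all $S$, then $h(S,P)\geq h(S)/2$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Put $\omega=1/(2qN)$. List $P$ in random order as $a_1,\ldots,a_q$, and let $P_j=\{a_1,\ldots,a_j\}$. Call step $j$ \emph{bad} if
\[
h(S,P_{j-1})\geq L/4\quad\text{and}\quad h(S\smallsetminus a_j,P_{j-1})>(1+\omega)h(S,P_{j-1}).
\]
If no step is bad, Lemma \ref{monomials}(3) gives $h(S,P_j)\geq(1-jN\omega)h(S)\geq h(S)/2$ by induction.

Fix $j$ and order $[q^5]$ at random. Let $P'$ consist of the first $j-1$ elements and $S_\sigma$ of the first $\sigma$. The triple formed by $S_\sigma$, $P'$ and the $\sigma$th element $a$ is distributed as $(S,P_{j-1},a_j)$. By Lemma \ref{monomials}(1), the numbers
\[
\phi_\sigma=\ln\max\{h(S_\sigma,P'),L/4\}
\]
lie in an interval of length $\ln(4kN^t)$. Adding one element to $S$ at most doubles $h$. Together with Lemma \ref{monomials}(2) this gives $\phi_\sigma-\phi_{\sigma-1}\leq2\rho_a$, and $\rho_a$ has mean at most $t/(\sigma-q)$. Over the range of $\sigma$, the expected total increase of $\phi$ is thus at most $4t$, and the expected total decrease is at most $4t+\ln(4kN^t)$.

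A bad step is a decrease of at least $\ln(1+\omega)$. So step $j$ is bad with probability $O(t\log q/(\omega q^5))=O(t\log q/q^3)$. The sum over $j$ is less than $0.1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{null}]
For $0\leq i\leq100t$, let $M^i$ be the module generated by $\bigotimes_{r>iN}W_r$, subject to all relations $j$ of squarefree degree with
\[
(y_1\ox\cdots\ox y_{iN}\ox j)\ct\tau\equiv0\mod\eps.
\]
Each $M^i_S$ is a quotient of the image of a matrix of rank at most $k$ over $K[[\pi]]$, so $M^i$ is admissible. The hypothesis on the $y_r$ gives $L/2\leq\dim M^i_S\leq kL$.

Tensoring with $y_{iN+1}\ox\cdots\ox y_{(i+1)N}$ defines a map $M^{i+1}\to M^i$ that is injective in squarefree degrees. Its cokernel $\overline{M}^i$ is admissible. For every $S$,
\[
\sum_{i<100t}\frac{\dim\overline{M}^i_S}{\dim M^i_S}\leq\sum_{i<100t}\ln\frac{\dim M^i_S}{\dim M^{i+1}_S}\leq\ln2k\leq t.
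\]
Fix $i$ for which the summand on the left has mean at most $1/100$. By Lemma \ref{monomials}(1), the ratio $h_{\overline{M}^i}(S,P)/h_{M^i}(S)$ has mean at most $2/100$, so it is less than $1/2$ with probability at least $0.96$. Lemma \ref{raise} now gives
\[
h_{\overline{M}^i}(S,P)<h_{M^i}(S,P)
\]
with probability at least $0.86$. In that event $M^{i+1}\to M^i$ is nonzero in a degree that equals $N$ on $P$. By Lemma \ref{division}, one of $y_{iN+1},\ldots,y_{(i+1)N}$ is nonzero in a fiber at some point on $P$.
\end{proof}

\section{Proof of Main Theorem}

Let $\Fr(T)\leq k$ and put $s=t^{101}$. For now assume $d\geq s$, and divide $[d]$ into $s$ \emph{blocks} $I_1,\ldots,I_s$ whose sizes differ by at most one. Write $B_a=V_{I_a}$. For a set $J$ of blocks, $B_J$ and $U_J$ refer to their union.

The algorithm will compute a short list of rank one tensors on each block, such that $T(x_1\ox\cdots\ox x_s)=0$ whenever every $x_a\in B_a$ is killed by its list. To prove that the lists have this property, we fix vectors with
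\[
T(x_1\ox\cdots\ox x_s)\neq0
\]
and construct, in four lemmas, approximate rank one tensors that do not kill them. The parameters are
\[
q_2=2t^4,\quad m=q_2^5,\quad q_1=8m,\quad\theta=\frac1{4q_2^2},\quad\delta=\frac{\theta}{t+1},\quad\Lambda=\frac1\delta.
\]

For every block take $g_a,g_a'\in B_a$ with independent indeterminate coordinates. Let $E_a$ be an abstract plane with basis $g_a,g'_a$, mapping to $B_a$ in the obvious way. Put $\Delta_a=g_a\ox g'_a-g'_a\ox g_a$ and $\Delta_R=\bigotimes_{a\in R}\Delta_a\in E_R\ox E_R$.

For a set $Z$ of blocks, the space $A_Z=E_Z/\{j:j\ct T=0\}$ has dimension at most $k$. For $R\subset Z$ let $D_R$ be the image of $\Delta_R\ox E_{Z\smallsetminus R}^{\ox2}$ in $A_Z\ox A_Z$. Call $R$ \emph{good in $Z$} if $D_R\subset\sum_{b\in Z\smallsetminus R}D_{\{b\}}$.

\begin{lemma}\label{good}
All but at most $k^2$ of the $t$-element subsets of $Z$ are good in $Z$.
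\end{lemma}

\begin{proof}
If $R$ is not good, choose $w_R\in D_R$ outside $\sum_{b\notin R}D_{\{b\}}$. That sum contains $D_{R'}$ for every other $t$-element set $R'$. So the $w_R$ are linearly independent.
\end{proof}

\begin{lemma}\label{fiber}
There are a set $J$ of $m$ blocks and $u\in U_J\ox\OO$ with $\val u(x_J)<\delta$, such that
\begin{equation}\label{skew}
\big((z\ct u)\ox(z'\ct u)\big)(\Delta_R)\equiv0\mod\eps
\end{equation}
for all $t$-element sets $R\subset J$ and all $z,z'\in B_{J\smallsetminus R}\ox\OO$. Moreover, the coordinates of the $g_b,g_b'$, $b\in J$, are algebraically independent over the field of coefficients of $u$.
\end{lemma}

\begin{proof}
Choose at random a pool of $q_1^5$ blocks and, among the other blocks, $q_1^2\Lambda$ disjoint groups of $m$ blocks each. This uses $O(t^{100})\leq s$ blocks. Restrict $T$ to the planes $E_a$ on the pool, and contract the unused blocks with their $x_a$. Form each of $W_1,\ldots,W_{q_1^2}$ as the product of $\Lambda$ groups, and let $y_r$ be the product of the corresponding $x_a$. Proposition \ref{null} applies with $q=q_1$.

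Let $P$ be a random $q_1$-element subset of the pool. By Lemma \ref{good}, the probability that some $t$-element subset $R$ of some group is not good in $P\cup R$ is at most
\[
q_1^2\Lambda\,k^2\binom mt\Big/\binom{q_1+t}{t}\leq q_1^2\Lambda\,2^{-t}<\tfrac12.
\]
So we can fix the arrangement, $P$, $r$ and a point $\xi$ on $P$ such that all these sets are good and $y_r\neq0$ in $W_r(\xi)$. Only the indeterminates of the pool enter the construction of $\xi$, so we may keep the others independent over its field of coefficients.

For each group $J$ in $W_r$, let $N_J$ be the quotient of $B_J\ox\OO$ by the multiples of $\eps$ and by all $\xi(j)$ with $j\in B_J\ox E_P$ and $j\ct T=0$. The module $W_r(\xi)$ is a quotient of $\bigotimes_JN_J$, so $\bigotimes_Jx_J\neq0$ in the latter. Hence there are cyclic summands $\OO/\eps^{\alpha_J}$ of the $N_J$ in which the coordinates $c_J$ of $x_J$ satisfy $\sum_J\val c_J<\min_J\alpha_J$. For some $J$ we have $\val c_J<\delta\alpha_J$. Lift the projection onto that summand to $u\in B_J^*\ox\OO$, and substitute $\eps^{1/\alpha_J}$ for $\eps$.

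Now $\val u(x_J)<\delta$, and modulo $\eps$ the functional $\xi\ox u$ kills every $j$ with $j\ct T=0$. In particular $u\in U_J\ox\OO$ after a change by a multiple of $\eps$. Also, modulo $\eps$, the product of $\xi\ox(z\ct u)$ and $\xi\ox(z'\ct u)$ is a functional on $A_{P\cup R}\ox A_{P\cup R}$. It kills $D_{\{b\}}$ for $b\in P$, since $(\xi_b\ox\xi_b)(\Delta_b)=0$. So it kills $D_R$. As $\xi$ is primitive, this gives \eqref{skew}.
\end{proof}

\begin{lemma}\label{blockproduct}
There are a set $Y'$ of at least $2t^3-t$ blocks and primitive $p_b\in B_b^*\ox\OO$, $b\in Y'$, such that $\bigotimes_bp_b$ is congruent modulo $\eps^\delta$ to an element of $U_{Y'}\ox\OO$, and $\sum_b\val p_b(x_b)<t\delta$.
\end{lemma}

\begin{proof}
Restrict the tensor $u$ of Lemma \ref{fiber} to the planes $E_b$, $b\in J$. They are generic, so the restriction has valuation less than $\delta$. Apply Proposition \ref{null} with $q=q_2$, with every $W_r$ a line and $y_r=\eps^\theta$. We get a set $P'\subset J$ of size $q_2$ and a point $\eta$ on $P'$ at which every relation has valuation greater than $\theta$.

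Put $\ell_b=(\mathrm{id}\ox\eta_b)(\Delta_b)$. After scaling by a unit, and exchanging the names of $g_b$ and $g'_b$ if necessary, $\ell_b=g'_b-\lambda_bg_b$ with $\lambda_b\in\OO$. By \eqref{skew}, the element $((z\ct u)\ox\mathrm{id})(\Delta_R)$ times any element of $E_{P'\smallsetminus R}$ is a relation. Evaluating at $\eta$ gives
\begin{equation}\label{nil}
\Big(\bigotimes_{b\in R}\ell_b\Big)\ct u\equiv0\mod\eps^\theta\qquad\text{for all }R\subset P',\ |R|=t.
\end{equation}

Divide $P'$ into sets $Y_1,\ldots,Y_t$ of size $2t^3$. We modify a vector $z=\bigotimes_{b\in J}z_b$ in rounds, starting from $x_J$. In round $i$, put $\nu=\val u(z)$ and let $u'$ be the contraction of $u$ with the $z_b$ for $b\notin Y_i$. Suppose that $\val(\ell_b\ct u')<\nu+\delta$ for some $b\in Y_i$. Then we replace $z_b$ by $\ell_b$, and the other factors in $Y_i$ by suitable basis vectors, so that the new $\val u(z)$ is less than $\nu+\delta$.

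If all $t$ rounds went this way, we would end with $\val u(z)<(t+1)\delta=\theta$, contrary to \eqref{nil}. So in some round $i$ we have
\begin{equation}\label{stop}
\val u'(x_{Y_i})=\nu<t\delta,\qquad\ell_b\ct u'\equiv0\mod\eps^{\nu+\delta}\quad\text{for all }b\in Y_i.
\end{equation}

Consider the partial derivatives with respect to the coordinates of the $g'_b$, $b\in Y_i$. We let them kill the coefficients of $u$ and extend them to the present field $K$. They act on $u'$ only through the $i-1$ scalars $\lambda_a$ used in earlier rounds. Their values on these scalars generate a submodule of $\OO^{i-1}$, which by Nakayama's lemma is generated by the values of at most $i-1$ of the derivatives. Remove from $Y_i$ the blocks to which those derivatives belong, and call the rest $Y'$.

Let $b\in Y'$ and let $v$ be a basis vector of $B_b$. From the derivative of $g'_b$ in direction $v$ subtract an $\OO$-linear combination of the chosen derivatives. We obtain a derivation $\partial$ with $\partial u'=0$, $\partial g'_b=v$ and $\partial g_b=0$. Applying it to \eqref{stop} gives
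\[
v\ct u'\equiv(\partial\lambda_b)\,(g_b\ct u')\mod\eps^{\nu+\delta}.
\]
Define $p_b(v)=\partial\lambda_b$. Use this congruence for each $b\in Y'$ in turn, and contract the removed blocks with their $x_a$. The result is an element $u''\in U_{Y'}\ox\OO$ with
\[
u''\equiv\alpha\bigotimes_{b\in Y'}p_b\mod\eps^{\nu+\delta},\qquad\alpha\in\OO.
\]
Make the $p_b$ primitive by moving scalars into $\alpha$. Then $\val\alpha+\sum_b\val p_b(x_b)=\nu$, and division by $\alpha$ finishes the proof.
\end{proof}

\begin{lemma}\label{rankone}
Put $\gamma=\delta/t$. There are a set $Y$ of $t$ blocks and rank one tensors $p_b=\bigotimes_{i\in I_b}p_i$, $b\in Y$, with $p_i\in V_i^*\ox\OO$ primitive, such that $\bigotimes_bp_b$ is congruent modulo $\eps^\gamma$ to an element of $U_Y\ox\OO$, and $\val p_b(x_b)<\gamma/t$ for every $b\in Y$.
\end{lemma}

\begin{proof}
Start with the $p_b$ of Lemma \ref{blockproduct}. After scaling by a unit, $p_b(e)=1$ for some product $e$ of basis vectors. For each splitting of $I_b$ into two parts write $e=e'\ox e''$, and consider the minors
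\[
p_b(y'\ox y'')-p_b(y'\ox e'')\,p_b(e'\ox y''),
\]
where $y',y''$ are basis vectors. If they all vanish modulo $\eps^\gamma$, then splitting off one factor at a time shows that $p_b$ has rank one modulo $\eps^\gamma$. Otherwise a flattening of $p_b$ has a $2\times2$ submatrix with Smith form $\operatorname{diag}(1,\eps^\beta)$, where $\beta<\gamma$.

Suppose that the second case occurs for $t$ blocks. The Kronecker product of these submatrices has size $2^t$, and its elementary divisors have valuation less than $\delta$. Every matrix congruent to it modulo $\eps^\delta$ is therefore nonsingular. So an element of $U_{Y'}\ox\OO$ has a flattening of rank at least $2^t>k$, which is impossible.

Also, fewer than $t^3$ blocks have $\val p_b(x_b)\geq\delta/t^2$. Hence at least $t$ blocks have neither defect. Keep $t$ of them, replace their $p_b$ by the rank one approximations, and contract every other block of $Y'$ with its $e$.
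\end{proof}

We can now define the lists. They come from differentiating a generic linear dependence, a variant of Kronecker's parametrization in elimination theory, see \cite{GLS}.

Take vectors $e_i,h_i\in V_i$, $i\in[d]$, with indeterminate coordinates. For a block $b$ put
\[
e_{(b)}=\bigotimes_{i\in I_b}e_i,\qquad h_{(b)}=\sum_{i\in I_b}h_i\ox\bigotimes_{j\in I_b\smallsetminus i}e_j.
\]
Let $Y$ be a set of $t$ blocks. The $2^t$ tensors
\[
T_S=\Big(\bigotimes_{b\in S}h_{(b)}\ox\bigotimes_{b\in Y\smallsetminus S}e_{(b)}\Big)\ct T,\qquad S\subset Y,
\]
lie in a space of dimension at most $k$ over $\FF(e,h)$. In a fixed order of the subsets, take the first $T_S$ that is a combination of earlier ones. This determines a dependence $\sum_Sc_ST_S=0$ whose last nonzero coefficient is $1$. Put
\[
F_Y(Z)=\sum_{S\subset Y}c_S\prod_{b\in S}Z_b.
\]
Let $G$ be a partial derivative of $F_Y$ with respect to the variables $Z$, of any order, including zero. Write $\nabla_iG$ for its gradient with respect to $h_i$. This is a multilinear polynomial in $Z$ with coefficients in $V_i^*\ox\FF(e,h)$.

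\begin{definition}
The \emph{candidates} of block $b$ are the tensors
\[
\bigotimes_{i\in I_b}\nabla_iG(Z)
\]
for all $Y\ni b$, all such $G$ and all $Z\in\{0,\ldots,d\}^Y$. In the \emph{symmetric variant}, used when $T$ is symmetric, we fix $i_0\in I_b$ and take the powers $(\nabla_{i_0}G(Z))^{\ox|I_b|}$ instead.
\end{definition}

There are at most $(2s(d+1))^t$ candidates for each block. Intersect their span with $U_{\{b\}}\ox\FF(e,h)$, and let $C_b\subset U_{\{b\}}$ be the smallest subspace over $\FF$ whose extension to $\FF(e,h)$ contains the intersection.

\begin{lemma}\label{candidates}
$T$ vanishes on $C_1^\perp\ox\cdots\ox C_s^\perp$.
\end{lemma}

\begin{proof}
Otherwise we may take $x_a\in C_a^\perp$ for all $a$ above. Choose $Y$ and the $p_b$ by Lemma \ref{rankone}, and only then adjoin $e,h$ to $K$. Each $p_i(e_i)$ is a unit, so we may rescale to $p_i(e_i)=1$. The $p_i$ do not depend on $h$. Put
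\[
z_b=p_b(h_{(b)})=\sum_{i\in I_b}p_i(h_i).
\]
Since $\bigotimes_bp_b$ lies in $U_Y\ox\OO$ modulo $\eps^\gamma$, we have $\val F_Y(z)\geq\gamma$.

Differentiate $F_Y$ successively by the variables of one of its maximal monomials. After at most $t$ steps we reach a nonzero constant, which has valuation $0$. So there are a derivative $G$ and a block $b\in Y$ such that $G'=\partial G/\partial Z_b$ satisfies
\[
G'(z)\neq0,\qquad\val G(z)\geq\val G'(z)+\gamma/t.
\]
For $i\in I_b$, the gradient of the series $G(z)$ with respect to $h_i$ is $\nabla_iG(z)+G'(z)p_i$, and its valuation is at least $\val G(z)$. Hence
\[
p_i\equiv-\nabla_iG(z)/G'(z)\mod\eps^{\gamma/t}.
\]

Thus, modulo $\eps^{\gamma/t}$, the tensor $p_b$ is a scalar multiple of $\bigotimes_i\nabla_iG(z)$. If $T$ is symmetric, then $p_b$ is symmetric modulo $\eps^\gamma$, so $p_i\equiv p_i(e_{i_0})p_{i_0}$, and $p_b$ is likewise congruent to a multiple of $(\nabla_{i_0}G(z))^{\ox|I_b|}$. Both expressions have degree at most $d$ in each coordinate of $z$. By interpolation they are combinations of the candidates.

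So every coefficient of the series $p_b$ with exponent less than $\gamma/t$ lies in the span of the candidates. It also lies in $U_{\{b\}}\ox K$. Therefore it lies in $C_b\ox K$ and kills $x_b$. This contradicts $\val p_b(x_b)<\gamma/t$.
\end{proof}

\begin{prop}\label{core}
For any $d$, a decomposition of $T$ over $\FF$ of length $\exp(t^{O(1)}\log^22d)$ can be found in time $n^{O(1)}\exp(t^{O(1)}\log^22d)$. If $T$ is symmetric, the same holds for a Waring decomposition of the form $T(v^{\ox d})$.
\end{prop}

\begin{proof}
If $d<s$, find for each $i\in[d]$ a basis of the image of the flattening into $V_i^*$, and expand $T$ in these bases. This gives at most $k^s$ terms. Now let $d\geq s$.

Draw $k$ independent random values of $(e,h)$, and compute all candidates at each of them. A value of $T_S$, or of one of its derivatives in $h$, costs at most $d^t$ queries. The $c_S$ are found by linear algebra. So are their derivatives, from
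\[
\sum_S(\partial c_S)T_S=-\sum_Sc_S\,\partial T_S,
\]
in which only the earlier, independent $T_S$ occur on the left.

Let $\widetilde C_b$ be the span of the sampled candidates of block $b$. We claim that $C_b\subset\widetilde C_b$. Suppose that the samples drawn so far span a space meeting $C_b$ in a proper subspace $C'$. By the definition of $C_b$, some combination of the candidates lies in $C_b\ox\FF(e,h)$ but not in $C'\ox\FF(e,h)$. By Cramer's rule its coefficients may be taken of degree polynomial in $k$, $d$ and the number of candidates. Its value at the next sample lies in $C_b\smallsetminus C'$. Since $\dim C_b\leq k$, the claim follows.

Choose a basis $(w_j)$ of $\widetilde C_b$ among the sampled candidates. It has at most $\kappa=k(2s(d+1))^t$ elements. Choose equally many random product vectors $z_l\in B_b$. Inverting the matrix $(w_j(z_l))$ gives a projection
\[
\Pi_b:B_b^*\to\widetilde C_b,\qquad\Pi_b(u)=\sum_{j,l}\beta_{jl}\,u(z_l)\,w_j.
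\]
The transpose of $1-\Pi_b$ has image in $C_b^\perp$. Lemma \ref{candidates} therefore gives
\[
\big((1-\Pi_1)\ox\cdots\ox(1-\Pi_s)\big)T=0.
\]
Expanding writes $T$ as a sum of at most $(1+\kappa^2)^s$ terms. Each is a known rank one tensor on a nonempty union of blocks, times a contraction of $T$ with a product vector on those blocks. The contraction has a black box, has $\Fr\leq k$, and has order at most $d(1-1/(2s))$. We decompose it recursively. The depth of the recursion is $O(s\log2d)$, which gives the stated length and time.

If $T$ is symmetric, so are its contractions, and we use the symmetric variant throughout. On $v^{\ox d}$ each resulting term is a multiple of some $\ell_1^{a_1}\cdots\ell_r^{a_r}$ with $r=O(s^2\log2d)$. Up to a nonzero integer, this product is a coefficient of $(c_1\ell_1+\cdots+c_r\ell_r)^d$ as a polynomial in $c$. Interpolation writes it as a combination of $(d+1)^r$ powers.
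\end{proof}

It remains to make the dependence on $d$ polynomial. The next lemma shows that all but $O(k^2)$ factors act through a small commutative algebra. For a related stabilization in tensors of large order, see \cite{DK}.

\begin{lemma}\label{stable}
Let $T\neq0$ and $d\geq k^2+2k+2$. In time $(ndk)^{O(1)}$ one can find a set $I\subset[d]$ with $|I|\geq d-k^2-2k$, a commutative unital algebra $\mathcal{A}$ of dimension at most $k^2$, linear maps $X_i:V_i\to\mathcal{A}$, and at most $k^2$ product vectors $z_j\in V_I$ and functionals $\lambda_j\in\mathcal{A}^*$, such that
\begin{equation}\label{split}
\Big(\bigotimes_{i\in I}v_i\Big)\ct T=\sum_j\lambda_j\Big(\prod_{i\in I}X_i(v_i)\Big)\,(z_j\ct T).
\end{equation}
If $T$ is symmetric, the $X_i$ may be taken equal.
\end{lemma}

\begin{proof}
For disjoint $A,A'\subset[d]$, let $r(A,A')$ be the rank of the matrix on $V_A\times V_{A'}$ obtained by evaluating $T$ at generic vectors on the other factors. It is monotone in $A$ and $A'$, is at most $k$, and can be found by sampling. Start with empty sets. While there are distinct new indices $i,j$ with $r(A\cup i,A'\cup j)>r(A,A')$, add them. This stops with $|A|,|A'|\leq k$. Put $r=r(A,A')$ and $I_0=[d]\smallsetminus(A\cup A')$.

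Let $M(v)$ be the matrix obtained from $v=(v_i)_{i\in I_0}$. We have $r(A\cup i,A')=r(A,A'\cup i)=r$ for each $i\in I_0$. So, generically, the row and column spaces of $M(v)$ do not depend on any $v_i$, and are constant. Hence $M(v)$ is a fixed linear function of the $r\times r$ matrix $\Phi(v)$ obtained by evaluating it at $r$ random product vectors on each side. Fix $g$ with $\Phi(g)$ invertible.

Display only the arguments $i\neq j$. Since $r(A\cup i,A'\cup j)=r$, a Schur complement vanishes:
\[
\Phi(v_i',v_j')=\Phi(v'_i,v_j)\,\Phi(v_i,v_j)^{-1}\,\Phi(v_i,v'_j).
\]
So $\Phi(v'_i,\cdot)\Phi(v_i,\cdot)^{-1}$ is independent of all arguments other than the $i$th. Let $X_i(v'_i)$ be its value for $v_i=g_i$. Then
\[
\Phi(v)=\Big(\prod_{i\in I_0}X_i(v_i)\Big)\Phi(g),
\]
with the factors in any order. Thus $X_i(V_i)$ commutes with $X_j(V_j)$ for $i\neq j$.

Choose at most $r^2$ indices whose spaces $X_i(V_i)$ span $\sum_{i\in I_0}X_i(V_i)$, and remove them from $I_0$ to get $I$. For $i\in I$, the space $X_i(V_i)$ commutes with this span, and hence with itself. These spaces therefore generate a commutative algebra $\mathcal{A}$ of $r\times r$ matrices.

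The left side of \eqref{split} is a linear function of $\prod_{i\in I}X_i(v_i)$. Choose random $z_j$ whose products form a basis of the span of all such products, and let the $\lambda_j$ extend the dual basis. This gives \eqref{split}.

If $T$ is symmetric, fix $i_0\in I$. Symmetry of $\Phi$ gives $X_i(v)=X_{i_0}(v)X_i(g_{i_0})$, and the constant factors can be absorbed in the $\lambda_j$.
\end{proof}

\begin{lemma}\label{algebra}
Let $\mathcal{A}$ be a commutative unital algebra of dimension at most $k^2$, let $\lambda\in\mathcal{A}^*$, and let $1\leq d'\leq d$. A Waring decomposition of $y\mapsto\lambda(y^{d'})$ of length $d^2\exp(t^{O(1)})$ can be found in time $d^{O(1)}\exp(t^{O(1)})$.
\end{lemma}

\begin{proof}
The radical $\mathfrak{r}$ of $\mathcal{A}$ is the kernel of the trace form, and a random $\vartheta\in\mathcal{A}$ generates $\mathcal{A}/\mathfrak{r}$. So we can write $y=\varphi_y(\vartheta)+w_y$, where $\varphi_y$ is a polynomial of degree less than $k^2$ and $w_y\in\mathfrak{r}$, both linear in $y$. Let $L_c$ be the Lagrange polynomials for the nodes $c=1,\ldots,k^2d$. Since $\mathfrak{r}^{k^2}=0$,
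\[
\lambda(y^{d'})=\sum_{j\leq\min(d',k^2)}\binom{d'}{j}\sum_c\varphi_y(c)^{d'-j}\,\lambda\big(L_c(\vartheta)w_y^j\big).
\]
The last factor is a form of degree $j\leq k^2$ in $y$. Its polarization is explicit, and its flattenings factor through $\mathcal{A}$. Proposition \ref{core}, with $k^2$ in place of $k$, writes it as a combination of $\exp(t^{O(1)})$ powers $\ell(y)^j$. Finally, each $\varphi_y(c)^{d'-j}\ell(y)^j$ is a combination of $d'+1$ powers of linear forms, by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One random query decides whether $T=0$. If $d<k^2+2k+2$, use Proposition \ref{core}. Otherwise compute \eqref{split}. Each $z_j\ct T$ has order at most $k^2+2k$, so Proposition \ref{core} decomposes it with length $\exp(t^{O(1)})$. Polarizing the output of Lemma \ref{algebra} decomposes $\lambda_j(\prod_iX_i(v_i))$ with length $d^2\exp(t^{O(1)})$. Multiply out and sum over $j$. Since $t=O(\log2k)$, the length and time are as claimed.
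\end{proof}

\section{Sums of Powers}

A black box for a form gives only the diagonal values of its polarization $T$. We have $\Fr(T)=\Fr(f)$, and when this number is small the other values can be recovered quickly.

\begin{lemma}\label{polar}
From a black box for $f$ with $\Fr(f)\leq k$, one can construct in time $(ndk)^{O(1)}$ a procedure that evaluates $T$ in time $(ndk)^{O(1)}$.
\end{lemma}

\begin{proof}
The space $\mathcal{D}_j$ of derivatives of order $j$ is spanned by $\partial_w^jf$ for $k$ random directions $w$. The polynomials $\partial_w^jf$ and $\partial_v\partial_w^jf$ can be evaluated at any point by interpolating $f$ on a line or a plane. By sampling we find bases of the $\mathcal{D}_j$, and the matrices of $\partial_v:\mathcal{D}_j\to\mathcal{D}_{j+1}$ for each basis vector $v$. Then $T(v_1\ox\cdots\ox v_d)=\frac1{d!}\partial_{v_1}\cdots\partial_{v_d}f$ is obtained from a product of $d$ matrices of size at most $k$.
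\end{proof}

\begin{proof}[Proof of Theorem \ref{waring}]
We may assume $f\neq0$. Obtain a black box for $T$ from Lemma \ref{polar}. If $d<k^2+2k+2$, use Proposition \ref{core}. Otherwise the symmetric case of Lemma \ref{stable} gives
\[
f(v)=\sum_j\lambda_j\big(X(v)^{|I|}\big)\cdot(z_j\ct T)\big(v^{\ox(d-|I|)}\big).
\]
Lemma \ref{algebra} gives a Waring decomposition of the first factor of length $d^2\exp(t^{O(1)})$. Proposition \ref{core} gives one of the second factor of length $\exp(t^{O(1)})$. Each product $\ell^{|I|}\ell'^{\,d-|I|}$ is a combination of $d+1$ powers of linear forms. The total length is at most $d^3Q(k)$, and the time is $(nd)^{O(1)}Q(k)$.
\end{proof}

\end{document}
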